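\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\ve{\varepsilon}
\def\mf{\mathfrak}
\def\mc{\mathcal}
\def\Ad{\operatorname{Ad}}
\def\End{\operatorname{End}}
\def\Kak{\operatorname{Kak}}
\def\pr{\operatorname{pr}}

\title{Kakutani classes without rigidity\\ and generic mixing of induced maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an ergodic automorphism of zero entropy need not induce a rigid, or even a partially rigid, automorphism, and that its generic induced map can be mixing. Both phenomena occur for every non-standard ergodic unipotent translation on a finite volume quotient of a centre-free semisimple Lie group. We also treat the zero entropy case left out by the theorems of del Junco and Rudolph on residual properties of induced maps: for every ergodic automorphism of zero entropy, the generic induced map is either partially rigid, or mixing with minimal self-joinings.
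\end{abstract}

\section{Introduction}

Let $T$ be an ergodic automorphism of a non-atomic standard probability space $(X,\mu)$. Every set $A$ of positive measure carries the first return map $T_A$, which preserves the normalized restriction $\mu_A$ of $\mu$. Two automorphisms are \emph{Kakutani equivalent} if they have isomorphic induced maps \cite{Kak}. It is a classical problem to decide which dynamical and spectral properties can be produced by inducing (see \cite[Section 9]{KL}), and which of them are typical.

Properties expressing randomness are often available. Every ergodic $T$ induces a mixing automorphism \cite{FO}, one with Lebesgue maximal spectral type \cite{dlR1}, and one with countable Lebesgue spectrum \cite{AFT}. At the other extreme is rigidity. Recall that $T$ is \emph{partially rigid} if there are $\kappa>0$ and $n_k\to\infty$ with
\[
\liminf_{k\to\infty}\mu(E\cap T^{-n_k}E)\geq\kappa\mu(E)\quad\text{for every measurable }E,
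\]
and \emph{rigid} if one may take $\kappa=1$. The same definitions apply to flows. Partial rigidity forces zero entropy, so positive entropy is an obstruction to inducing it. To our knowledge no other obstruction was known, even for rigidity.

Typical behaviour refers to the Baire space of sets of positive measure, with the metric $\mu(A\triangle A')$. Conze \cite{Con} showed that $T_A$ is weakly mixing for a residual set of $A$. Del Junco and Rudolph \cite{dJR} proved that the generic $T_A$ is a K-automorphism if $T$ has positive entropy. They also proved that it is rigid and of rank one if $T$ is \emph{standard}, that is, Kakutani equivalent to an irrational rotation. This leaves the non-standard automorphisms of zero entropy. Since a generic automorphism of $(X,\mu)$ is rigid, one might expect the generic induced map to be rigid here too. We show that this is false.

Our examples are unipotent. Ratner proved that horocycle flows are standard \cite{Rat1} while their Cartesian squares are not \cite{Rat2}. Kanigowski, Vinhage and Wei \cite{KVW} determined all standard unipotent flows on semisimple quotients. Their main idea is that a matching of two orbits must contain a long block on which the orbits are algebraically close, because blocks of each fixed scale are too sparse to fill the matching. Lindenstrauss and Wei \cite{LW}, and recently Nguyen and Wei \cite{NW}, developed this into a classification of non-standard flows up to time change. These works study matchings that cover almost all of two orbit segments. We apply the idea of \cite{KVW} to matchings of an orbit with its own future, and we allow their density to be arbitrarily small.

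\subsection{Statement of Main Results}

Let $G$ be a connected semisimple Lie group with trivial centre and Lie algebra $\mf g$, let $\Gamma$ be a lattice, and let $\mu$ be the Haar probability measure on $G/\Gamma$. Let $U\in\mf g$ be a nonzero nilpotent element and $u_t=\exp(tU)$. By the Jacobson--Morozov theorem, $U$ lies in a subalgebra $\mf h\cong\mf{sl}(2,\R)$. As in \cite{NW}, we call $U$ \emph{splitting} if $\mf h$ is an ideal of $\mf g$. The translation $Tx=u_1x$ has zero entropy (see \cite{KVW2}).

\begin{theorem}\label{th1}
Suppose that $Tx=u_1x$ is ergodic on $G/\Gamma$ and that $U$ is not splitting.
\begin{enumerate}[(i)]
\item No automorphism Kakutani equivalent to $T$ is partially rigid. No integrable time change of the flow $(u_t)$ is partially rigid.
\item For a residual set of $A$, the map $T_A$ is mixing of all orders and has minimal self-joinings of all orders.
\end{enumerate}
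\end{theorem}

The hypotheses hold for every $U$ if $G$ is simple and $\dim G>3$. They also hold for the product of two horocycle flows. Part (ii) follows from part (i) and a general dichotomy.

\begin{theorem}\label{th2}
For an ergodic automorphism $T$ of zero entropy, exactly one of the following holds.
\begin{enumerate}[(a)]
\item For a residual set of $A$, the map $T_A$ is partially rigid.
\item For a residual set of $A$, the map $T_A$ is mixing of all orders and has minimal self-joinings of all orders.
\end{enumerate}
Moreover, (a) holds if and only if some automorphism Kakutani equivalent to $T$ is partially rigid.
\end{theorem}

For unipotent translations the picture is now complete.

\begin{corollary}\label{cor1}
Let $Tx=u_1x$ be ergodic on $G/\Gamma$. If $T$ is standard, its generic induced map is rigid. Otherwise its generic induced map is mixing. The first case occurs exactly when $U$ is splitting.
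\end{corollary}

Rigidity depends only on the maximal spectral type, so Theorem \ref{th1} also restricts the spectra in a Kakutani class. De la Rue \cite{dlR2} found a spectrum that cannot be induced from a rotation. In the classes above, the spectra of all rigid automorphisms are missing.

\begin{corollary}\label{cor2}
There is a real-analytic, volume preserving, ergodic diffeomorphism of a closed $6$-manifold which has zero entropy and induces no automorphism spectrally isomorphic to a rigid one.
\end{corollary}

Our methods leave two natural questions open.

\medskip
\textbf{Question 1.} In case (a) of Theorem \ref{th2}, must $T$ induce a rigid automorphism?

\textbf{Question 2.} Can $T$ as in Theorem \ref{th1} induce an automorphism with singular spectrum?

\subsection{A Reader's Guide}

Sections \ref{sec:ind} and \ref{sec:hom} collect background. Section \ref{sec:main} deduces Theorem \ref{th1} and the corollaries from Theorem \ref{th2} and a uniform non-recurrence statement, Theorem \ref{th:nonrec}.

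Theorem \ref{th:nonrec} is proved in Section \ref{sec:nonrec}. Kakutani--Bowen balls and the summation over scales come from \cite{KVW}. The use of a Remez-type inequality to exclude lattice elements follows \cite{LW}. We prove all the estimates in the form that we need.

Section \ref{sec:dich} proves Theorem \ref{th2} and involves no Lie groups. There we use zero entropy to turn orbit names into the words of a random code, by deleting few points. This is Shannon's random coding argument, applied in the spirit of Ornstein's random spacers \cite{Orn}. The passage from mixing to minimal self-joinings parallels King's theorem for rank one \cite{King}.

\section{Preliminaries on Induced Maps}\label{sec:ind}

Let $T$ be ergodic. For a set $C$ of positive measure, let $\mf A(C)$ be the space of its subsets of positive measure, modulo null sets, with the metric $\mu(A\triangle A')$. It is open in a complete metric space, so it is a Baire space. Put $\mf A=\mf A(X)$.

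A finite partition $P$ is regarded as a map to a finite alphabet. We fix an increasing sequence $(P_k)$ of finite partitions of $X$ that separates points. We use the following facts (see \cite{Shi} for (F2) and (F3)).

\begin{enumerate}[(F1)]
\item If $A_k\to A$ in $\mf A$, then for each $n$,
\[
\mu\{x\in A\cap A_k: T_{A_k}^jx=T_A^jx\text{ for }0\leq j\leq n\}\to\mu(A).
\]
Indeed, it suffices that the orbit of $x$ avoid $A_k\triangle A$ until its $n$-th return to $A$.
\item (Strong Rokhlin lemma.) Given an aperiodic automorphism, a finite partition, $N\geq1$ and $\xi>0$, there is a tower of height $N$ and measure at least $1-\xi$ whose base is independent of the partition.
\item (Abramov; Shannon--McMillan.) If $T$ has zero entropy, so does every $T_A$. Hence for any $P$, any $\gamma,\xi>0$ and all large $N$, at most $e^{\gamma N}$ of the $(T_A,P)$-names of length $N$ suffice to cover $\mu_A$-measure $1-\xi$.
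\item (\cite{Con}, \cite{dJR}.) The sets $A$ with $T_A$ weakly mixing are dense in $\mf A$.
\end{enumerate}

An \emph{$r$-fold self-joining} of $T_A$ is a probability measure on $A^r$, invariant under $T_A\times\dots\times T_A$, with all marginals equal to $\mu_A$. Self-joinings form a compact convex set under convergence on products of measurable sets. We write $\Pi$ for the product joining and $\Delta^n$ for the joining carried by the graph of $T_A^n$. For a joining $\lambda$, let $\lambda_P$ be the law of $(P(x_1),\dots,P(x_r))$. Such vectors are compared in the $\ell^1$ norm, which does not decrease when $P$ is refined.

The map $T_A$ has \emph{minimal self-joinings of all orders} if, for every ergodic self-joining, the coordinates split into mutually independent groups, within each of which they differ by fixed powers of $T_A$.

For $\kappa>0$ put
\[
\mc R_k(\kappa)=\big\{A\in\mf A:\ \mu_A\{x:P_k(x)=P_k(T_A^nx)\}>\kappa\text{ for some }n\geq k\big\}.
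\]
These sets are open by (F1), and they decrease with $k$.

\begin{lemma}\label{lem:R}
If $A\in\bigcap_k\mc R_k(\kappa)$, then $T_A$ is partially rigid.
\end{lemma}
\begin{proof}
Let $n_k$ witness $A\in\mc R_k(\kappa)$, and pass to a subsequence with $\Delta^{n_k}\to\lambda$. Then $\lambda\{P_j(x)=P_j(y)\}\geq\kappa$ for every $j$, so the diagonal has measure at least $\kappa$. The restriction of $\lambda$ to the diagonal is invariant and dominated by $\Delta^0$. By ergodicity it is a multiple of $\Delta^0$. Hence $\lambda(E\times E)\geq\kappa\mu_A(E)$ for every $E$.
\end{proof}

\section{Preliminaries on Homogeneous Spaces}\label{sec:hom}

In Sections \ref{sec:hom}--\ref{sec:nonrec} we put $X=G/\Gamma$. Except in the proof of Corollary \ref{cor1}, we assume there the hypotheses of Theorem \ref{th1}.

\subsection{$\mf{sl}(2,\R)$ Triples}

Identify $G$ with $\Ad(G)\subset GL(\mf g)$. Let $\mf g^+$ be the smallest ideal containing $U$, and let $\mf g^0$ be the complementary ideal. Then $\mf h\subset\mf g^+$ and $G=G^+\times G^0$, and we write $g=(g^+,g^0)$. Fix a Euclidean norm on $\mf g$ with $\mf g^+\perp\mf g^0$, and use the operator norm on $G$.

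Let $U,Z,V$ be a basis of $\mf h$ with $[Z,U]=2U$, $[Z,V]=-2V$ and $[U,V]=Z$. As $G$ is linear, there is a corresponding homomorphism $\varphi:SL(2,\R)\to G$. Its kernel lies in $\{\pm I\}$, and $\varphi\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)=u_t$. Put $a_\tau=\exp(\tau Z/2)$, so that $a_\tau u_ta_{-\tau}=u_{e^\tau t}$. By Mautner's lemma, an $a_1$-invariant function in $L^2(\mu)$ is $u_1$-invariant. So $a_1$ is ergodic.

Choose an $\mf h$-invariant complement $\mf r$ of $\mf h$, and let $\pr:\mf g\to\mf r$ be the projection along $\mf h$. The space $\mf r$ has a basis of chains $Y^j_0,\dots,Y^j_{m_j}$ with
\[
[U,Y^j_0]=0,\qquad [U,Y^j_i]=Y^j_{i-1}\ \ (i\geq1),\qquad [Z,Y^j_i]=(m_j-2i)Y^j_i.
\]
Let $\mf r_0$ be spanned by the chains with $m_j=0$. It commutes with $\mf h$. That $U$ is not splitting means exactly that $d:=\max_jm_j\geq1$.

\subsection{Kakutani--Bowen Balls}

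For a $2\times2$ matrix, $|\cdot|$ denotes the largest absolute value of an entry. Put
\[
B(\delta)=\{\varphi(h)\exp Y:\ |h-I|\leq\delta,\ Y\in\mf r,\ \|Y\|\leq\delta\}.
\]
The map $(h,Y)\mapsto\varphi(h)\exp Y$ is a local diffeomorphism at $(I,0)$, and $\varphi(SL(2,\R))$ is closed. So we may fix $\delta_0\in(0,1/2)$ such that the coordinates $(h,Y)$ are unique on $B(\delta_0)$, and such that for $Y,Y'\in\mf r$ of norm at most $\delta_0$,
\begin{equation}\label{eq:unique}
\exp(Y)\exp(-Y')\in\varphi(SL(2,\R))\quad\Longrightarrow\quad Y=Y'.
\end{equation}

\begin{definition}[cf.\ \cite{KVW}]
For $L\geq1$ and $\delta\leq\delta_0$, let $\Kak(L,\delta)$ be the set of $\varphi(h)\exp Y\in B(\delta)$ with
\[
|h_{21}|\leq\delta/L\qquad\text{and}\qquad\|\Ad(u_t)Y\|\leq\delta\ \text{ for all }|t|\leq L.
\]
\end{definition}

This is a compact neighbourhood of the identity, decreasing in $L$.

\begin{lemma}\label{lem:renorm}
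If $g=\varphi(h)\exp Y\in\Kak(L,\delta)$, then $a_{-\log L}\,g\,a_{\log L}=\varphi(h')\exp Y'$, where $|h'-I|\leq\delta$ and $Y'=\bar Y+O(\delta L^{-1/2})$ for some $\bar Y\in\mf r_0$ of norm $O(\delta)$.
\end{lemma}
\begin{proof}
The conjugation divides $h_{12}$ by $L$ and multiplies $h_{21}$ by $L$. Write $Y=\sum c_{ij}Y^j_i$. The $Y^j_0$-coefficient of $\Ad(u_t)Y$ is $\sum_ic_{ij}t^i/i!$. It is $O(\delta)$ on $[-L,L]$, so $c_{ij}=O(\delta L^{-i})$. The conjugation multiplies $Y^j_i$ by $L^{i-m_j/2}$, so the new coefficients are $O(\delta L^{-m_j/2})$.
\end{proof}

\subsection{Sublevel Sets}

We use two known estimates.

\begin{lemma}[Remez inequality, \cite{BG}]\label{lem:remez}
If $q$ is a real polynomial of degree at most $d$, $I$ is an interval and $E\subset I$ is measurable, then $\sup_I|q|\leq(4|I|/|E|)^d\sup_E|q|$.
\end{lemma}

\begin{lemma}\label{lem:good}
Let $\mc V$ be a finite-dimensional normed space of real-analytic maps $G\to\mf r$, and let $\mc C\subset G$ be compact. There are $C,\alpha>0$ such that, for all nonzero $f\in\mc V$ and all $\ve>0$, the set $\{g\in\mc C:\|f(g)\|\leq\ve\|f\|\}$ has Haar measure at most $C\ve^\alpha$.
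\end{lemma}

On a small ball, with $\|f\|$ replaced by the supremum over that ball, this is \cite[Proposition 3.4]{KM} applied to the coordinates of $f$. By analyticity each such supremum is a norm on $\mc V$, and finitely many balls cover $\mc C$.

\section{Proof of Theorem \ref{th1}}\label{sec:main}

The next theorem says that however the orbits are reparametrized, few points can come back close to their starting position at the same moment.

\begin{theorem}\label{th:nonrec}
Let $S$ be an automorphism of a probability space $(\Omega,\nu)$. Let $\pi:\Omega\to X$ be measurable, with $\pi_*\nu\ll\mu$ and $\pi(S\omega)=u_{r(\omega)}\pi(\omega)$ for a positive integrable function $r$. Then for every $\ve>0$ there is a neighbourhood $\mc N$ of the identity in $G$ with the following property. If $Q$ is an automorphism of $(\Omega,\nu)$ that commutes with $S$, and $\pi(Q\omega)=u_{\rho(\omega)}\pi(\omega)$ for a measurable function $\rho$, then
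\[
\nu\{\omega:\ |\rho(\omega)|\geq1\text{ and }\pi(Q\omega)\in\mc N\pi(\omega)\}\leq\ve.
\]
\end{theorem}

The point is that $\mc N$ does not depend on $Q$. We first derive the main results from Theorems \ref{th:nonrec} and \ref{th2}.

\begin{proof}[Proof of Theorem \ref{th1}]
Suppose that some $T_A$ is partially rigid along $(n_k)$ with constant $\kappa$. Apply Theorem \ref{th:nonrec} with $\ve=\kappa/2$, $\Omega=A$, $S=T_A$, and $\pi$ the inclusion. The return time $r$ is integrable by Kac's lemma. For $Q_k=T_A^{n_k}$ we have $\rho\geq1$.

Partition $X$ into countably many Borel sets $E$, so small that $y\in\mc Nx$ whenever $x,y$ lie in the same set. By Fatou's lemma,
\begin{equation}\label{eq:fatou}
\liminf_k\nu\{x:Q_kx\in\mc Nx\}\geq\sum_E\liminf_k\nu(E\cap Q_k^{-1}E)\geq\kappa.
\end{equation}
This is a contradiction. So no induced map of $T$ is partially rigid, and alternative (a) of Theorem \ref{th2} fails. That theorem now gives (ii) and the first assertion of (i).

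Next let $\alpha>0$ satisfy $\int\alpha\,d\mu=1$. The associated time change is $\psi_tx=u_{\rho(x,t)}x$, where $\int_0^{\rho(x,t)}\alpha(u_sx)\,ds=t$. It preserves $\nu=\alpha\mu$. We have $\rho(x,1)=\int_0^1\alpha(\psi_sx)^{-1}ds$, so $\int\rho(\cdot,1)\,d\nu=1$. Thus Theorem \ref{th:nonrec} applies to $S=\psi_1$ and $Q=\psi_t$. If $(\psi_t)$ were partially rigid along $t_k\to\infty$, then \eqref{eq:fatou} would hold with $Q_k=\psi_{t_k}$. Since $\rho(x,t_k)\to\infty$ almost everywhere, this is again a contradiction.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
If $U$ is splitting, the flow $(u_t)$ is standard by \cite[Theorem 1.1]{KVW}. The suspension of $T$ is an ergodic circle extension of this flow, so $T$ is standard by \cite[Theorem 7.3]{ORW}. The generic induced map of a standard automorphism is rigid \cite{dJR}. If $U$ is not splitting, the generic induced map is mixing by Theorem \ref{th1}, and so $T$ is not standard. For Corollary \ref{cor2}, take $G=PSL(2,\mathbb C)$ and $\Gamma$ cocompact.
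\end{proof}

\section{Proof of Theorem \ref{th:nonrec}}\label{sec:nonrec}

\textbf{Outline of the proof:} If $\pi(Q\omega)=g\pi(\omega)$ with $g$ small, we assign to $\omega$ the largest dyadic $L$ with $g\in\Kak(L,\delta)$. We show that the points of scale $L$ occupy a polynomially small part of each orbit window of length $L^{1+\eta}$. These bounds are summable over $L$. A point that belongs to no finite scale must have $|\rho|<1$. The estimate at a single scale is the following.

\begin{proposition}\label{prop:gap}
There are $\delta\in(0,\delta_0]$, $\eta>0$, $C>0$ and an almost everywhere finite measurable function $L_0:X\to[1,\infty]$ such that the following holds whenever $L\geq L_0(x)$.
\begin{enumerate}[(i)]
\item Let $g_i=\varphi(h_i)\exp Y_i\in\Kak(L,\delta)$ for $i=1,2$, and let $|s|,|t|\leq L^{1+\eta}$. If $u_sg_1x=g_2u_tx$, then
\[
Y_2=\Ad(u_t)Y_1\qquad\text{and}\qquad\varphi(h_2)=u_s\varphi(h_1)u_{-t}.
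\]
\item Let $g\in B(\delta/2)\cap\Kak(L,\delta)$ and $g\notin\Kak(2L,\delta)$. Consider the $t\in[0,L^{1+\eta}]$ such that $u_sgx\in\Kak(L,\delta)u_tx$ for some $|s|\leq L^{1+\eta}$. They are covered by $d+1$ intervals of total length at most $CL^{1+\eta-\eta/d}$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:nonrec}]
Put $r_i=\sum_{0\leq j<i}r\circ S^j$. By the ergodic theorem and $\pi_*\nu\ll\mu$, there is $M\geq1$ for which
\[
\Omega_0=\{\omega:\ L_0(\pi\omega)\leq M,\ r(\omega)\geq1/M,\ r_i(\omega)\leq Mi\text{ for all }i\geq1\}
\]
has measure at least $1-\ve/4$. Given $Q$, put $\Omega_1=\Omega_0\cap Q^{-1}\Omega_0$. For a power of two $L\geq M$, let $E_L$ be the set of $\omega\in\Omega_1$ such that $\pi(Q\omega)=g\pi(\omega)$ for some $g$ as in Proposition \ref{prop:gap}(ii).

Let $I=\lfloor L^{1+\eta}/M\rfloor$. Suppose that $\omega\in E_L$, with corresponding element $g$, and that $S^i\omega\in E_L$ for some $0\leq i\leq I$. The numbers $t=r_i(\omega)$ and $s=r_i(Q\omega)$ lie in $[0,L^{1+\eta}]$, and
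\[
u_sg\pi(\omega)=\pi(S^iQ\omega)=\pi(QS^i\omega)\in\Kak(L,\delta)u_t\pi(\omega).
\]
The values of $t$ for distinct such $i$ differ by at least $1/M$, because $S^i\omega\in\Omega_0$. By Proposition \ref{prop:gap}(ii) there are $O(ML^{1+\eta-\eta/d})$ such $i$.

The same bound holds for the number of visits to $E_L$ among any $I$ consecutive points of an orbit, as one sees by starting at the first visit. Integrating,
\[
\nu(E_L)=O(M^2L^{-\eta/d}),
\]
with a constant independent of $Q$. Choose a power of two $L_1\geq M$ so that these bounds, summed over dyadic $L\geq L_1$, give at most $\ve/2$. Put $\mc N=B(\delta/2)\cap\Kak(L_1,\delta)$.

Let $\omega\in\Omega_1\setminus\bigcup_{L\geq L_1}E_L$ and $x=\pi(\omega)$. Suppose that $\pi(Q\omega)=gx$ with $g=\varphi(h)\exp Y\in\mc N$. Then $g\in\Kak(L,\delta)$ for every $L$, and $u_{-\rho(\omega)}gx=x$. Apply Proposition \ref{prop:gap}(i) with $g_1=g$, $g_2=e$, $s=-\rho(\omega)$, $t=0$ and $L$ large. It gives $\varphi(h)=u_{\rho(\omega)}$, so $|\rho(\omega)|\leq\delta<1$.

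Hence the set in the statement lies in $(\Omega\setminus\Omega_1)\cup\bigcup_{L\geq L_1}E_L$, which has measure at most $\ve$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:gap}}

\textbf{Outline of the proof:} Two alignments of scale $L$ produce an element that fixes $x$. After renormalization it has moderate norm and almost preserves $\mf h$. For typical $x$ it must then be trivial. So both alignments come from the same pair of lifts to $G$, where the divergence is polynomial.

\medskip
Fix a compact set $\mc K\subset X$ of positive measure. Fix $\delta_1>0$ such that no $m\neq e$ with $\|m-I\|\leq\delta_1$ fixes a point of $\mc K$.

\begin{lemma}\label{lem:dioph}
There is $\beta>0$ such that, for almost every $x$ and all large integers $\tau$ with $a_{-\tau}x\in\mc K$, the identity is the only $m\in G$ that fixes $a_{-\tau}x$ and satisfies
\begin{equation}\label{eq:dioph}
\|m\|\leq e^{\beta\tau},\qquad\|\pr\Ad(m)U\|\leq e^{-\tau/4},\qquad\|m^0-I\|\leq\delta_1.
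\end{equation}
\end{lemma}

We prove the lemma in Section \ref{sec:dioph}.

\begin{proof}[Proof of Proposition \ref{prop:gap}]
The constants $\delta$ and $\eta$ are chosen below. By the ergodic theorem for $a_{-1}$, for almost every $x$ and all large $L$ there is an integer $\tau\in[\log L,(1+\eta)\log L]$ with $a_{-\tau}x\in\mc K$. We take $L_0(x)$ so large that this holds, that Lemma \ref{lem:dioph} applies to $\tau$, and that $L$ exceeds the finitely many constants required below.

(i) The element $u_{-t}g_2^{-1}u_sg_1$ fixes $x$, so its conjugate $m$ by $a_{-\tau}$ fixes $a_{-\tau}x$. Put $\sigma=\tau-\log L\in[0,\eta\log L]$. In the notation of Lemma \ref{lem:renorm},
\[
m=a_{-\sigma}\,u_{-t/L}\,\exp(-Y_2')\,\varphi(h_2')^{-1}\,u_{s/L}\,\varphi(h_1')\,\exp(Y_1')\,a_\sigma.
\]
Each factor has norm $O(L^{c\eta})$, where $c$ depends only on $G$ and $U$. Replacing $Y_i'$ by $\bar Y_i$ gives an element that preserves $\mf h$. After enlarging $c$, we therefore have
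\[
\|m\|=O(L^{c\eta}),\qquad\|\pr\Ad(m)U\|=O(L^{-1/2+c\eta}).
\]
Also $m^0=(g_2^0)^{-1}g_1^0=I+O(\delta)$. If $\eta$ and $\delta$ are small enough, \eqref{eq:dioph} holds for large $L$. Hence $m=e$, that is,
\[
\varphi(h_2)\exp Y_2=\big(u_s\varphi(h_1)u_{-t}\big)\exp(\Ad(u_t)Y_1).
\]
Thus $\exp(Y_2)\exp(-\Ad(u_t)Y_1)\in\varphi(SL(2,\R))$. Conjugation by $a_{-\log L}$ preserves this subgroup and replaces the two vectors by
\[
Y_2'\qquad\text{and}\qquad\Ad(u_{t/L})Y_1'=\bar Y_1+O(L^{-1/2+c\eta}).
\]
Both have norm at most $\delta_0$ when $\delta$ is small and $L$ is large. By \eqref{eq:unique} they are equal. This gives the first identity, and the second follows.

(ii) Write $g=\varphi(h)\exp Y$, and let $t$ be as in the statement. We apply (i) with $g_1=g$. There are two ways in which $g$ can fail to lie in $\Kak(2L,\delta)$.

\textbf{Case I.} $|h_{21}|>\delta/(2L)$. By (i), the lower right entry of $h_2$ is $\pm(h_{22}-th_{21})$. So $|th_{21}|\leq3$, and $t\leq6L/\delta$. Since $d\geq1$, this suffices.

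\textbf{Case II.} $\|\Ad(u_{t_0})Y\|>\delta$ for some $|t_0|\leq2L$. The polynomial $p(t)=\Ad(u_t)Y-Y$ has degree at most $d$. It satisfies $p(0)=0$ and $\|p(t_0)\|\geq\delta/2$. Let $\Lambda=L^{1+\eta}\geq2L$. Markov's inequality for derivatives of polynomials gives
\[
\frac\delta2\leq2L\sup_{[-\Lambda,\Lambda]}\|p'\|\leq2d^2L^{-\eta}\sup_{[-\Lambda,\Lambda]}\|p\|.
\]
By (i), our $t$ belongs to $E=\{t\in[-\Lambda,\Lambda]:\|p(t)\|\leq2\delta\}$. Apply Lemma \ref{lem:remez} to the component of $p$ in the direction of its largest value. This yields $|E|=O(\Lambda L^{-\eta/d})$. Finally, $E$ has at most $d+1$ components, since $\|p\|^2$ has degree at most $2d$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:dioph}}\label{sec:dioph}

The proof of the claim below is where we need $U$ not to be splitting. For $\Phi\in\End(\mf g)$ define $f_\Phi:G\to\mf r$ by
\[
f_\Phi(g)=\pr(\Phi_gU),\qquad\Phi_g=\Ad(g)\,\Phi\,\Ad(g)^{-1}.
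\]
These maps form a finite-dimensional space $\mc V$ of analytic maps, on which we fix a norm.

\medskip
\textbf{Claim.} If $f_\Phi=0$, then $\Phi$ acts on $\mf g^+$ as a scalar.

\medskip
Choose $j$ with $m_j>0$ and put $W=Y^j_0$. Since $W$ commutes with $U$,
\[
\Ad(\exp tW)\Phi_gU=\Phi_{\exp(tW)g}U\in\mf h\quad\text{for all }t.
\]
Hence $[W,\Phi_gU]\in\mf h$. Write $\Phi_gU=c_1U+c_2Z+c_3V$. Then
\[
[W,\Phi_gU]=-c_2m_jW-c_3[V,W]
\]
also lies in $\mf r$, so it vanishes. As $[V,W]$ is a nonzero multiple of $Y^j_1$, we get $c_2=c_3=0$.

So $\Ad(g)^{-1}U$ is an eigenvector of $\Phi$ for every $g$. The eigenvalue is continuous in $g$ and takes finitely many values, so it is constant. These vectors span $\mf g^+$, which proves the claim.

\medskip
By the claim and linear algebra, the restriction of $\Phi$ to $\mf g^+$ is within $O(\|f_\Phi\|)$ of a scalar. Take $\Phi=\gamma\in G$ with $\|f_\gamma\|$ small. Since $\det\gamma^+=1$, the scalar has modulus $1+O(\|f_\gamma\|)$. Since $\gamma$ preserves the relation $[Z,U]=2U$, the scalar is within $O(\|f_\gamma\|)$ of its square. Therefore
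\begin{equation}\label{eq:gamma}
\|\gamma^+-I\|=O(\|f_\gamma\|)\quad\text{whenever }\|f_\gamma\|\text{ is small enough}.
\end{equation}

Let $\mc K_\tau$ be the set of points of $\mc K$ fixed by some $m\neq e$ satisfying \eqref{eq:dioph}. Choose a compact $\mc C\subset G$ whose projection contains $\mc K$. If $g\in\mc C$ and $g\Gamma\in\mc K_\tau$, then $m=g\gamma g^{-1}$ for some $\gamma\in\Gamma$ with
\[
\|\gamma\|=O(e^{\beta\tau}),\qquad\|f_\gamma(g)\|\leq e^{-\tau/4}.
\]
For large $\tau$ we must have $\|f_\gamma\|\geq e^{-\tau/8}$. Otherwise \eqref{eq:gamma} gives $\|m^+-I\|\leq\delta_1$. Then $\|m-I\|\leq\delta_1$, contrary to the choice of $\delta_1$. By Lemma \ref{lem:good}, each $\gamma$ thus accounts for a set of $g\in\mc C$ of measure $O(e^{-\alpha\tau/8})$.

Since $\Gamma$ is discrete and consists of matrices of determinant one, its elements of norm at most $R$ are separated by a fixed negative power of $R$, up to a constant. So there are $O(R^D)$ of them, for some $D$. Consequently
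\[
\mu(\mc K_\tau)=O(e^{(D\beta-\alpha/8)\tau}).
\]
Take $\beta=\alpha/(16D)$. The Borel--Cantelli lemma, applied to the sets $a_\tau\mc K_\tau$, completes the proof. \qed

\section{Proof of Theorem \ref{th2}}\label{sec:dich}

From now on $T$ is an arbitrary ergodic automorphism of $(X,\mu)$.

\medskip
\textbf{Outline of the proof:} Proposition \ref{prop:code} produces open sets of $A$ on which every dependence between two copies of $T_A$ comes from long coinciding names, up to a bounded shift. Proposition \ref{prop:edit} removes such shifts by deleting few points. So if mixing fails for a somewhere dense set of $A$, we obtain partial rigidity.

\begin{proposition}\label{prop:code}
Let $T$ have zero entropy. Let $P$ be a finite partition, $r\geq2$, $\ve>0$, and let $\mc O\subset\mf A$ be open and nonempty. There are a nonempty open set $\mc O'\subset\mc O$ and integers $H\geq1$ and $L\geq H/\ve$ such that every $A\in\mc O'$ has the following properties.
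\begin{enumerate}[(i)]
\item For every $2$-fold self-joining $\lambda$ of $T_A$ there are numbers $c_s\geq0$, $|s|<H$, with sum $c\leq1$, such that
\begin{equation}\label{eq:convex}
\Big\|\lambda_P-\sum_{|s|<H}c_s\Delta^s_P-(1-c)\Pi_P\Big\|\leq\ve.
\end{equation}
Moreover, for a set of pairs $(x,y)$ of $\lambda$-measure at least $c-\ve$, there is $|s|<H$ such that $x$ and $T_A^{-s}y$ have the same $(T_A,P)$-name of length $L$.
\item Every $r$-fold self-joining $\lambda$ of $T_A$ with pairwise independent coordinates satisfies $\|\lambda_P-\Pi_P\|\leq\ve$.
\end{enumerate}
\end{proposition}

For the second proposition, fix $B,C\in\mf A$ and a finite partition $P$, and put $\theta=\mu(C)/\mu(B)$. For $x\in B$, follow the $T$-orbit from $x$ up to, but not including, $T_B^Lx$. Let $W_L(x)$ be the word formed by the values of $P$ at the points of $C$ on this segment. By Kac's lemma and the ergodic theorem, its length satisfies $|W_L|/L\to\theta$ almost everywhere.

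\begin{proposition}\label{prop:edit}
Let $0<\ve\leq1/10$, $0\leq H\leq\ve L$ and $n\geq(L+2H)/\ve$. Suppose that
\begin{gather}
\mu_B\{x:|W_L(x)|<(1-\ve)\theta L\}\leq\ve^2,\label{eq:full}\\
\mu_B\{x:W_L(x)=W_L(T_B^{n+s}x)\text{ for some }|s|\leq H\}\geq\kappa.\label{eq:match}
\end{gather}
Then there are $A\subset C$ with $\mu(A)\geq(1-8\ve)\mu(C)$ and $n'\geq\theta n/2$ such that
\[
\mu_A\{x:P(x)=P(T_A^{n'}x)\}\geq(\kappa-3\ve)/2.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th2}]
\textbf{Step 1.} \emph{If some $T_B$ is partially rigid, then for every $C_0\in\mf A$ the map $T_A$ is partially rigid for a residual set of $A\in\mf A(C_0)$.}

Let $T_B$ be partially rigid along $(n_i)$ with constant $\kappa$. Fix $k$, $C\in\mf A(C_0)$ and a small $\ve$, and take $P=P_k$. Choose $L$ satisfying \eqref{eq:full}. The function $W_L$ takes countably many values, so by Fatou's lemma $\mu_B\{W_L=W_L\circ T_B^{n_i}\}\geq\kappa/2$ for large $i$. Proposition \ref{prop:edit}, with $H=0$, gives a subset of $C$ that lies in $\mc R_k(\kappa/5)$ and is within $8\ve$ of $C$. So each $\mc R_k(\kappa/5)$ meets $\mf A(C_0)$ in a dense open set, and Lemma \ref{lem:R} applies.

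This proves the last assertion of the theorem. Indeed, suppose that $S$ is partially rigid and that $S_{C_0}$ is isomorphic to an induced map of $T$. By Step 1 for $S$, some $S_A$ with $A\subset C_0$ is partially rigid. It is isomorphic to an induced map of $T$, and Step 1 for $T$ gives (a). The converse is trivial.

A mixing map of a non-atomic space is not partially rigid, so (a) and (b) exclude each other. It remains to prove (b) when no induced map of $T$ is partially rigid. We assume this from now on.

\medskip
\textbf{Step 2.} \emph{The generic $T_A$ is mixing.}

It suffices to show, for all $j$ and $\eta>0$, that the set
\[
\{A:\limsup_n\|\Delta^n_{P_j}-\Pi_{P_j}\|\leq\eta\}
\]
has dense interior. Suppose not. Then the sets $A$ violating this inequality are dense in some nonempty open set $\mc U$. We show that $\mc R_k(\eta/5)$ is dense in $\mc U$ for every $k\geq j$. By Baire's theorem and Lemma \ref{lem:R}, this contradicts our assumption.

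Given a nonempty open $\mc U_1\subset\mc U$, choose $0<\ve\leq\min(1,\eta)/100$ and a nonempty open $\mc O$ whose $9\ve$-neighbourhood lies in $\mc U_1$. Apply Proposition \ref{prop:code} with $P=P_k$. Pick $B\in\mc O'$ such that $\|\Delta^n_P-\Pi_P\|>\eta$ for infinitely many $n$.

For such $n$ and $\lambda=\Delta^n$, inequality \eqref{eq:convex} gives $\eta<\ve+2c$. So \eqref{eq:match} holds with $C=B$ and $\kappa=\eta/2-2\ve$. Condition \eqref{eq:full} is trivial, since $|W_L|=L$. For $n$ large, Proposition \ref{prop:edit} gives a set in $\mc U_1\cap\mc R_k(\eta/5)$, as required.

\medskip
\textbf{Step 3.} \emph{Joinings.}

Apply Proposition \ref{prop:code} with $P=P_k$ and $\ve=1/k$, for all $k$ and $r$. We obtain a residual set of $A$ with two properties:
\begin{itemize}
\item every $2$-fold self-joining of $T_A$ lies in the closed convex hull of $\{\Delta^n:n\in\Z\}\cup\{\Pi\}$;
\item every pairwise independent self-joining of $T_A$ is the product measure.
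\end{itemize}
By Step 2 we may also assume that $T_A$ is mixing. Then $\{\Delta^n:n\in\Z\}\cup\{\Pi\}$ is compact, so by Milman's theorem it contains the extreme points of its closed convex hull. In particular it contains every ergodic $2$-fold self-joining.

In an ergodic $r$-fold self-joining, any two coordinates are therefore either independent or related by a power of $T_A$. Choose one coordinate from each class of related ones. These are pairwise independent, hence independent. So $T_A$ has minimal self-joinings of all orders.

Finally, consider the laws of $(T_A^{n_1}x,\dots,T_A^{n_r}x)$ as all differences $|n_i-n_j|$ tend to infinity. By mixing, every limit point is pairwise independent, so it is the product measure. Thus $T_A$ is mixing of all orders.
\end{proof}

\subsection{Proof of Proposition \ref{prop:edit}}

Put $\ell=\lceil(1-\ve)\theta L\rceil$, $m=\lfloor n/(L+2H)\rfloor$ and $m'=\lceil(1-\ve)m\rceil$. Note that $mL\geq(1-3\ve)n$. Call $x\in B$ \emph{usable} if $W_L(x)$ and $W_L(T_B^nx)$ both have length at least $\ell$. Call it \emph{matched} if it belongs to the set in \eqref{eq:match}. The points that are not usable have $\mu_B$-measure at most $2\ve^2$.

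For $0\leq i<m$ write $x_i=T_B^{H+i(L+2H)}x$. By (F2), take a $T_B$-tower of height $2n$ and $\mu_B$-measure at least $1-\ve$, whose base $D$ is independent of the partition recording which $x_i$ are usable and which are matched. Let $D_0$ be the set of $x\in D$ with at least $m'$ usable $x_i$. By Markov's inequality, $\mu_D(D_0)\geq1-2\ve$.

For $x\in D_0$, select the first $m'$ indices $i$ with $x_i$ usable. If $x_i$ is matched, let $s_i$ be the least shift witnessing this. Otherwise let $s_i=0$. Keep the first $\ell$ points of $C$ on the segment defining $W_L(x_i)$, and the first $\ell$ points of $C$ on the segment defining $W_L(T_B^{n+s_i}x_i)$. Since $|s_i|\leq H$, all these segments are disjoint, and in each half of the column they occur in the order of $i$.

Let $A$ be the set of kept points and $n'=m'\ell$. Then $n'\geq(1-5\ve)\theta n\geq\theta n/2$, and
\[
\mu(A)=2n'\mu(D_0)\geq(1-8\ve)\mu(C).
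\]
In each column, $T_A^{n'}$ carries the kept points of the lower half to those of the upper half, in order. It preserves the value of $P$ on the points that come from matched $x_i$.

The average over $D$ of the number of matched $x_i$ is at least $\kappa m$. Discarding $D\setminus D_0$ lowers this average by at most $2\ve m$. Discarding the unselected indices lowers it by at most $\ve m$. So at least a proportion $\kappa-3\ve$ of the kept points in the lower halves come from matched $x_i$. The lower halves contain half of $A$, and the proposition follows. \qed

\subsection{Proof of Proposition \ref{prop:code}}

\textbf{Outline of the proof:} We cut a long name into cells and keep a slightly shorter window in each cell, at a random offset. Different names receive independent offsets. By zero entropy there are so few names that all the resulting words look independent of one another, in all relative positions. This gives control of all joinings at once.

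\medskip
By (F4), choose $A_0\in\mc O$ with $S=T_{A_0}$ weakly mixing. Let $\nu=\mu_{A_0}$, and let $p$ be the law of $P$ under $\nu$. Fix $\xi>0$ so small that $\mc O$ contains the closed $3\xi$-ball about $A_0$, and that every term $O(\xi)$ below is at most $\ve$. The implied constants depend only on $r$ and the number $|P|$ of atoms.

\medskip
\textbf{Step 1: typical names.} Let $\psi(x)$ be the $\ell^1$ distance from $p$ to the empirical law of $P(x),\dots,P(S^{K-1}x)$. Choose $K$ with $\int\psi\,d\nu<\xi$. Choose $H\geq K/\xi$ and put $J=H+K$. Let $M$ be large and $N=MH$.

For a word $w$ of length $MJ$ and $b\in\{0,\dots,K-1\}^M$, define a word $v=v(w,b)$ of length $N$ by
\[
v_{mH+j}=w_{mJ+b_m+j}\qquad(0\leq m<M,\ 0\leq j<H).
\]
The positions $mH,\dots,mH+H-1$ form the $m$-th \emph{cell}. Take $b$ uniformly at random. For $|s|<H$, let $q_s(w)$ be $1/N$ times the expected vector of counts of the pairs $(v_j,v_{j+s})$.

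Let $w(x)$ be the $(S,P)$-name of $x$ of length $MJ$. For $w=w(x)$, the law of $v_{mH+j}$ is at distance $\psi(S^{mJ+j}x)$ from $p$. For $s\geq0$, the contribution of the $m$-th cell to $Nq_s(w)$ is a fixed function of $w_{mJ},\dots,w_{(m+2)J-1}$, except for the last cell. Negative $s$ are obtained by transposition.

Since $S^J$ is ergodic, as $M\to\infty$ the average of these distances tends to $\int\psi\,d\nu$ almost everywhere. Likewise $q_s(w(x))$ tends to a probability vector $q_s$ that does not depend on $x$. Combine this with (F3). For all large $M$ there is a set $\mc W$ of words with
\[
|\mc W|\leq e^{\xi^2M/r^4},\qquad\nu\{x:w(x)\in\mc W\}\geq1-\xi,
\]
such that every $w\in\mc W$ satisfies
\begin{equation}\label{eq:typical}
\sum_{j<N}\|\operatorname{law}(v_j)-p\|\leq\xi N,\qquad\|q_s(w)-q_s\|\leq\xi\quad(|s|<H).
\end{equation}
Put $L=\lfloor\xi N\rfloor$. We take $M$ so large that $H\leq\xi N$ and $L\geq H/\ve$.

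\medskip
\textbf{Step 2: the code.} Choose $b^w$, for $w\in\mc W$, independently and uniformly. Put $v^w=v(w,b^w)$.

A \emph{configuration} of order $k$, where $2\leq k\leq r$, is a tuple $z=(w_i,s_i)_{i=1}^k$ with $w_i\in\mc W$, $0\leq s_i<N$ and $\min_is_i=0$. Put $n_z=N-\max_is_i$. Let $F_z$ be the vector of counts of the $k$-tuples
\[
(v^{w_1}_{j+s_1},\dots,v^{w_k}_{j+s_k}),\qquad0\leq j<n_z.
\]
Call $z$ \emph{separated} if for all $i\neq i'$ either $w_i\neq w_{i'}$ or $|s_i-s_{i'}|\geq H$.

If $z$ is separated, the $k$ letters in each tuple depend on different offsets, so they are independent. By \eqref{eq:typical}, $\|\mathbb EF_z-n_zp^{\otimes k}\|\leq k\xi N$. If $z$ has order $2$ and is not separated, then $\mathbb EF_z=Nq_s(w_1)$ with $s=s_2-s_1$. In that case $\|\mathbb EF_z-n_zq_s\|\leq2\xi N$.

McDiarmid's inequality \cite{McD} concerns a function of independent variables that changes by at most $d_i$ when the $i$-th variable is changed. It says that the function deviates from its mean by at least $t$ with probability at most $2\exp(-2t^2/\sum d_i^2)$. Each entry of $F_z$ depends on at most $rM$ offsets, and one offset changes it by at most $rH$. So a deviation of $\xi N$ has probability at most $2e^{-2\xi^2M/r^3}$.

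The total number of entries, over all configurations, is at most
\[
r(|\mc W|N|P|)^r\leq r(N|P|)^re^{\xi^2M/r^3}.
\]
For large $M$ we can therefore fix the offsets so that
\begin{equation}\label{eq:code}
\begin{aligned}
\|F_z-n_zp^{\otimes k}\|&=O(\xi N)&&\text{for all separated }z\text{ of order }k,\\
\|F_z-n_zq_{s_2-s_1}\|&=O(\xi N)&&\text{for all other }z\text{ of order }2.
\end{aligned}
\end{equation}

\medskip
\textbf{Step 3: the open set.} By (F2), take an $S$-tower of height $MJ$ and $\nu$-measure at least $1-\xi$, whose base $D$ is independent of $w(\cdot)$. Put
\[
A_1=\{S^{mJ+b^{w(x)}_m+j}x:\ x\in D,\ w(x)\in\mc W,\ 0\leq m<M,\ 0\leq j<H\}.
\]
Then $\nu(A_1)\geq(1-\xi)^2H/J\geq1-3\xi$, so $A_1\in\mc O$. The set $A_1$ is a disjoint union of $T_{A_1}$-towers of height $N$, indexed by $w\in\mc W$. Every column of the tower $w$ has $P$-name $v^w$.

By (F1), $A_1$ has an open neighbourhood $\mc O'\subset\mc O$ with the following property. For $A\in\mc O'$, the columns that remain $T_A$-orbit segments cover $\mu_A$-measure at least $1-\xi$, and the law of $P$ under $\mu_A$ is within $O(\xi)$ of $p$. Fix such an $A$, and let $D_w$ be the base of the remaining part of the tower $w$.

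\medskip
\textbf{Step 4: joinings.} Let $\lambda$ be a $k$-fold self-joining of $T_A$, where $2\leq k\leq r$. For a configuration $z$ of order $k$ put $E_z=\prod_iT_A^{s_i}D_{w_i}$. Consider the sets
\[
(T_A\times\dots\times T_A)^jE_z,\qquad0\leq j<n_z,
\]
as $z$ varies. They partition the set of points all of whose coordinates lie in the towers. Each has measure $\lambda(E_z)$, and on it the values of $P$ form the $j$-th tuple counted by $F_z$. Hence
\begin{equation}\label{eq:decomp}
\Big\|\lambda_P-\sum_z\lambda(E_z)F_z\Big\|\leq k\xi,\qquad1-k\xi\leq\sum_z\lambda(E_z)n_z\leq1.
\end{equation}
The sets $E_z$ are disjoint, and each has a coordinate in $\bigcup_wD_w$. So $\sum_z\lambda(E_z)\leq k/N$. The errors in \eqref{eq:code} thus contribute only $O(\xi)$ when inserted in \eqref{eq:decomp}.

Let $k=2$. Define $c_s$ as the sum of $\lambda(E_z)n_z$ over the non-separated $z$ with $s_2-s_1=s$, and put $c=\sum_sc_s$. Then
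\begin{equation}\label{eq:almost}
\Big\|\lambda_P-\sum_{|s|<H}c_sq_s-(1-c)p\otimes p\Big\|=O(\xi).
\end{equation}
In the special case $\lambda=\Delta^s$ with $|s|<H$, we have $c_s\geq1-\xi-H/N\geq1-2\xi$. So \eqref{eq:almost} gives $\|\Delta^s_P-q_s\|=O(\xi)$. Substituting this back into \eqref{eq:almost} proves \eqref{eq:convex}.

For the pairs $(x,y)$ counted by $c_s$, the points $x$ and $T_A^{-s}y$ lie on the same level of the same tower. Their names of length $L$ agree unless $x$ lies on one of the top $L$ levels. These levels have measure at most $L/N\leq\xi$. This proves (i).

Finally, let $k=r$ and let $\lambda$ be pairwise independent. For each $j$, the union of the $j$-th levels of the towers has measure at most $1/N$. So two given coordinates lie on levels less than $H$ apart with probability at most $2H/N\leq2\xi$. Hence the sum of $\lambda(E_z)n_z$ over the non-separated $z$ is $O(\xi)$. Now \eqref{eq:code} and \eqref{eq:decomp} give $\|\lambda_P-p^{\otimes r}\|=O(\xi)$, which proves (ii). \qed

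\end{document}
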